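\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Common covers of graph manifolds]{When do two graph manifolds
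have a common finite cover?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify graph manifolds and their fundamental groups up to
commensurability. The complete invariant is a finite weighted graph,
considered up to scale, that is computed from the JSJ--decomposition by
linear programming. In particular, we classify the right-angled Artin
groups defined by trees up to commensurability. The same invariant also
classifies geometric amalgams of free groups.
\end{abstract}


\maketitle

\section{Introduction}\label{sec:intro}

A \emph{graph manifold} is a connected oriented 3--manifold $M$ obtained
from finitely many \emph{pieces} $M_v = \Sigma_v \times S^1$ by gluing
some of their boundary tori in pairs. Here $\Sigma_v$ is a compact
connected orientable surface with non-empty boundary and negative Euler
characteristic. We require that at least one pair of tori is glued and
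that no gluing matches the circle fibers on its two sides. The usual
definition allows arbitrary Seifert fibered pieces, but every
non-geometric graph manifold in that sense has a finite cover of the
above form~\cite{KL,LW}. So nothing is lost when studying
\emph{commensurability}, that is, when asking whether two manifolds have
homeomorphic finite covers or whether two groups have isomorphic finite
index subgroups.

Behrstock and Neumann classified graph manifold groups up to
quasi-isometry; the closed manifolds form a single class~\cite{BN}.
Commensurability is much finer. Neumann constructed invariants that
separate infinitely many classes and used them to classify closed
manifolds with two pieces~\cite{Neumann97}. A test case with boundary is
given by the right-angled Artin groups (RAAGs) defined by trees of
diameter at least three. These are graph manifold groups, and they are
all quasi-isometric~\cite{Droms,BN}. Casals-Ruiz, Kazachkov and Zakharov
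showed that a commensurability between two of them gives a solution of
a certain linear system, and classified the groups defined by trees of
diameter four and by paths~\cite{CKZ1,CKZ2}. As far as we know, the
commensurability problem has remained open beyond such special families,
for graph manifolds and even for trees. We solve it in general.

To state the answer we need some notation. Put
$\chi_v = -\chi(\Sigma_v)$ and let $h_v$ be the fiber of $M_v$, with
either orientation. Let $\calT_v$ be the set of boundary tori of $M_v$
that are glued. A torus $T \in \calT_v$ is glued to a torus $\bar T$ in
a piece $M_{w(T)}$. Orient $T$ as part of $\partial M_v$ and let
$h_T \in H_1(T)$ be the fiber of $M_{w(T)}$, oriented so that the
intersection number $p_T = h_T \cdot h_v$ is positive. Color $v$
\emph{black} if $M_v$ meets $\partial M$ and \emph{white} otherwise. The
\emph{charge} of a white vertex is the rational number $k_v$ defined by
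\begin{equation}\label{eq:charge}
  \sum_{T \in \calT_v} \frac{h_T}{p_T} = k_v h_v
  \quad \text{in } H_1(M_v;\QQ).
\end{equation}
It does not depend on the orientation of $h_v$ and it changes sign with
the orientation of $M$. For a black vertex we set $k_v = 0$.

A \emph{weighted graph} $W$ consists of a finite set $V$ of colored
vertices, a symmetric matrix $a = (a_{vw})$ of non-negative rational
numbers, and a rational vector $\kappa = (\kappa_v)$. Multiplying $a$ and
$\kappa$ by a rational $\lambda > 0$ gives $\lambda W$, and a weighted
graph isomorphic to some $\lambda W$ is \emph{proportional} to $W$. The
weighted graph $W(M)$ of a graph manifold has one vertex for each piece,
colored as above, and
\[
  a_{vw} = \frac{1}{\chi_v\chi_w}
  \sum_{T \in \calT_v,\ w(T) = w} \frac{1}{p_T},
  \qquad \kappa_v = \frac{k_v}{\chi_v^2}.
\]

\begin{definition}\label{def:balanced}
A partition $\calP$ of $V$ is \emph{balanced} if each class has a single
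color and there are positive rational \emph{weights} $\mu_v$, with sum
$1$ on each class, such that for all classes $\alpha,\beta$ the numbers
\[
  a_{\alpha\beta} = \sum_{w \in \beta} a_{vw}\mu_w
  \qquad\text{and}\qquad \kappa_\alpha = \kappa_v\mu_v
\]
do not depend on $v \in \alpha$. These numbers define the \emph{quotient}
$W/\calP$.
\end{definition}

In Section~\ref{sec:core} we show that $W$ has a coarsest balanced
partition. The corresponding quotient is the \emph{core} of $W$, denoted
$\core W$. Cores can be computed, and tested for proportionality, in
polynomial time. Our main theorem is proved in Section~\ref{sec:covers}.

\begin{alphatheorem}[Commensurability of graph manifolds]\label{thmA}
Suppose $M$ and $N$ are graph manifolds. Then $M$ and $N$ have finite
covers that are homeomorphic, preserving orientation, if and only if
$\core W(M)$ and $\core W(N)$ are proportional.
\end{alphatheorem}

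To disregard orientation, apply the theorem to both $N$ and $-N$. For
manifolds with boundary, an isomorphism of fundamental groups can
reverse the orientation of some pieces and preserve that of others. We
account for this in Section~\ref{sec:groups} using a weighted graph
$DW(M)$ in which each white vertex appears twice, with opposite charges
(Definition~\ref{def:double}).

\begin{alphatheorem}[Commensurability of graph manifold groups]
\label{thmB}
Suppose $M$ and $N$ are graph manifolds. Then $\pi_1(M)$ and $\pi_1(N)$
are commensurable if and only if either
\begin{enumerate}
\item both manifolds are closed and $\core W(M)$ is proportional to
  $\core W(N)$ or to $\core W(-N)$, or
\item both manifolds have boundary and $\core DW(M)$ is proportional to
  $\core DW(N)$.
\end{enumerate}
\end{alphatheorem}

For RAAGs the invariant is read directly from the defining tree
$\Gamma$. The vertices of $W(\Gamma)$ are the vertices of $\Gamma$ of
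valence at least two, all colored black. We set $\kappa = 0$ and
\[
  a_{vw} = \frac{1}{(\val v - 1)(\val w - 1)}
\]
if $v$ and $w$ are adjacent, with $a_{vw} = 0$ otherwise.

\begin{alphatheorem}[Commensurability of tree RAAGs]\label{thmC}
Suppose $\Gamma$ and $\Gamma'$ are finite trees of diameter at least
three. Then $A(\Gamma)$ and $A(\Gamma')$ are commensurable if and only
if $\core W(\Gamma)$ and $\core W(\Gamma')$ are proportional.
\end{alphatheorem}

Lastly, in Section~\ref{sec:amalgams} we attach a weighted graph $W(Y)$
to a surface amalgam $Y$. The fundamental groups of these complexes are
Lafont's geometric amalgams of free groups~\cite{Lafont}. Several
families of them were classified up to commensurability by Dani, Stark
and Thomas~\cite{DST}.

\begin{alphatheorem}[Commensurability of surface amalgams]\label{thmD}
Suppose $Y$ and $Y'$ are surface amalgams. Then $\pi_1(Y)$ and
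$\pi_1(Y')$ are commensurable if and only if $\core W(Y)$ and
$\core W(Y')$ are proportional.
\end{alphatheorem}

One step in Section~\ref{sec:groups} follows Clay's description of the cyclic splittings of a
RAAG~\cite{Clay}. He observes that if an element acts hyperbolically on a
tree, then its centralizer acts on a line, and so a large part of the
centralizer fixes an edge. When edge stabilizers are small, this forces
the splitting read from the cut vertices of the defining graph to be
canonical. We run the same argument with $\ZZ^2$ edge groups to turn an
abstract commensurability into a statement about weighted graphs
(Proposition~\ref{prop:tree}).

The behavior of $p_T$ and $k_v$ under finite covers is
known~\cite{LW,Neumann97}, and our construction of a common cover
follows the pattern of Leighton's theorem for graphs~\cite{Leighton}.
The difficulty beyond Leighton's setting is that the degrees with which
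the fibers are covered are unknown. They appear in
Definition~\ref{def:balanced} through the weights $\mu_v$, so ordinary
color refinement does not apply. The new ingredient is
Proposition~\ref{prop:coarsest}, which shows that a canonical quotient
exists anyway.

\section{Cores of weighted graphs}\label{sec:core}

In this section we construct the core. We first associate an averaging
operator to each balanced partition. We then use linear programs to
locate sets of vertices that all of these operators must respect.
Averaging the solutions of a linear program over a partition is a known
technique in the case of uniform weights~\cite{GKMS}.

\subsection*{Averaging}

Suppose $\calP$ is balanced with weights $\mu$. For any two systems of
weights $\mu$ and $\mu'$ for $\calP$, we can evaluate
$\sum_{v \in \alpha, w \in \beta} \mu'_v a_{vw} \mu_w$ in two ways. The
result is that $a_{\alpha\beta}$ computed with $\mu$ equals
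$a_{\beta\alpha}$ computed with $\mu'$. Hence $(a_{\alpha\beta})$ is
symmetric and independent of the weights. Also, either $\kappa$ vanishes
on $\alpha$ or $1/\kappa_\alpha = \sum_{v \in \alpha} 1/\kappa_v$. Thus
$W/\calP$ is a weighted graph that depends only on $\calP$.

For $x \in \RR^V$, write $x(\alpha) = \sum_{v \in \alpha} x_v$ and define
$Ex \in \RR^V$ by $(Ex)_v = \mu_v\, x(\alpha)$ for $v \in \alpha$.

\begin{lemma}\label{lem:average}
Suppose $x \in \RR^V$ and $v \in \alpha \in \calP$. Then
\begin{align*}
  (aEx)_v &= \sum_{\beta \in \calP} a_{\alpha\beta}\, x(\beta)
           = \sum_{u \in \alpha} \mu_u (ax)_u, \\
  \kappa_v (Ex)_v &= \kappa_\alpha\, x(\alpha)
           = \sum_{u \in \alpha} \mu_u \kappa_u x_u .
\end{align*}
\end{lemma}

\begin{proof}
For $w \in \beta$ we have
$\sum_{u \in \alpha} \mu_u a_{uw} = a_{\beta\alpha} = a_{\alpha\beta}$.
This gives the second equality in the first line. The others are
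immediate from Definition~\ref{def:balanced}.
\end{proof}

\begin{lemma}\label{lem:transitive}
Suppose $\calP$ is balanced and refines a partition $\calQ$. Then
$\calQ$ is balanced if and only if the partition it induces on
$W/\calP$ is balanced. In this case the two quotients are equal.
\end{lemma}

\begin{proof}
Given weights $\nu_\alpha$ for the induced partition, the numbers
$\nu_\alpha\mu_v$, for $v \in \alpha$, are weights for $\calQ$ with the
same quotient.

Conversely, suppose $\nu$ is a system of weights for $\calQ$. Let
$\gamma,\delta \in \calQ$ and let $\alpha \in \calP$ lie in $\delta$.
Applying Lemma~\ref{lem:average} to the restrictions of $\nu$ to
$\gamma$ and to $\delta$, extended by zero, we find
$\sum_{\beta \subseteq \gamma} a_{\alpha\beta}\,\nu(\beta) =
a_{\delta\gamma}$ and $\kappa_\alpha\, \nu(\alpha) = \kappa_\delta$. So
the numbers $\nu(\alpha)$ are weights for the induced partition, with the
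same quotient.
\end{proof}

\subsection*{The coarsest balanced partition}

The discrete partition is always balanced. We now find the one at the
other extreme.

\begin{proposition}\label{prop:coarsest}
Every weighted graph has a balanced partition that is refined by all of
its balanced partitions.
\end{proposition}

\begin{proof}
Call a partition $\calQ$ \emph{safe} if its classes have a single color
and every balanced partition refines it. The partition by colors is
safe. It suffices to show that a safe partition $\calQ$ that is not
balanced has a safe proper refinement.

For $\gamma \in \calQ$ we regard $\RR^\gamma$ as a subspace of $\RR^V$.
Consider the following linear maps on $\RR^\gamma$: the maps
$x \mapsto (ax)|_\delta$ for $\delta \in \calQ$, and the map
$x \mapsto (\kappa_v x_v)_{v \in \gamma}$. List them as
$L_1,\ldots,L_s$. For $0 \leq t \leq s$, let $K_t$ be the set of
probability vectors $x \in \RR^\gamma$ such that each of
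$L_1x,\ldots,L_tx$ is a constant vector. This is a rational polytope. If
for every $\gamma$ the polytope $K_s$ contains a vector that is positive
on $\gamma$, then it contains a rational one, and $\calQ$ is balanced.

Hence there are $\gamma$ and $t \geq 1$ such that $K_{t-1}$ contains a
positive vector but $K_t$ does not. The map $L_t$ takes values in
$\RR^\delta$ for some $\delta \in \calQ$. Let $c$ be the minimum over
$K_{t-1}$ of the largest coordinate of $L_tx$, and let
$K \subseteq K_{t-1}$ be the set on which this minimum is attained. Put
\begin{align*}
  S &= \{ v \in \gamma \mid x_v > 0 \text{ for some } x \in K \}, \\
  Z &= \{ v \in \delta \mid (L_tx)_v < c \text{ for some } x \in K \}.
\end{align*}
As $K$ is convex, a single $x \in K$ is positive on all of $S$ and has
$(L_tx)_v < c$ for all $v \in Z$. Clearly $S \neq \emptyset$, and
$Z \neq \delta$ by the definition of $c$. If $S = \gamma$ and
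$Z = \emptyset$, then $x$ is a positive vector in $K_t$, which is
impossible. So at least one of $S \subseteq \gamma$ and
$Z \subseteq \delta$ is a non-empty proper subset.

Now let $\calP$ be any balanced partition, with averaging operator $E$.
Since $\calP$ refines $\calQ$, the vector $Ex$ is again a probability
vector on $\gamma$. By Lemma~\ref{lem:average}, each $L_jEx$ is obtained
from $L_jx$ by averaging over the classes of $\calP$ with positive
weights. Averaging preserves constant vectors and does not increase the
largest coordinate. Therefore $Ex \in K$. But $Ex$ is positive on every
class of $\calP$ that meets $S$, and $L_tEx$ is less than $c$ on every
class of $\calP$ that meets $Z$. So $S$ and $Z$ are unions of classes of
$\calP$. Splitting $\gamma$ along $S$, or $\delta$ along $Z$, gives a
safe proper refinement of $\calQ$.
\end{proof}

\begin{corollary}\label{cor:core}
If $\calP$ is balanced, then $\core(W/\calP) = \core W$. Also,
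$\core(\lambda W) = \lambda \core W$. One can compute $\core W$, and
decide whether two cores are proportional, in polynomial time.
\end{corollary}

\begin{proof}
The first statement follows from Lemma~\ref{lem:transitive} and the
second is clear. The proof of Proposition~\ref{prop:coarsest} refines the
partition fewer than $|V|$ times. Each refinement, as well as the final
choice of weights, requires polynomially many linear programs of
polynomial size. These are solvable in polynomial time~\cite{Schrijver}.

To compare cores, run this procedure with ordered partitions. Begin with
a fixed order on the colors, list the maps $L_j$ according to the order
of the classes, and use the first class $\gamma$ that fails. Split along
$S$ if possible and along $Z$ otherwise, and place the chosen subset
before its complement. Every step is invariant under isomorphism and
scaling. On a core the procedure ends with the discrete partition, so it
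orders the vertices canonically. Thus only one bijection between two
cores has to be tested.
\end{proof}

\section{Finite covers of graph manifolds}\label{sec:covers}

Here we prove Theorem~\ref{thmA}. We begin by checking that passing to a
finite cover only rescales the core. For the converse, we construct
covers of the individual pieces and then assemble them, for $M$ and for
$N$, along the same graph.

The tori and the fibrations of a graph manifold are unique up to
isotopy~\cite{Waldhausen}, so $W(M)$ is an invariant of the oriented
manifold $M$. The \emph{dual graph} of $M$ has a vertex for each piece
and an edge for each pair $\{T,\bar T\}$. Orient $\Sigma_v$ so that its
boundary circles $c_T$ satisfy $c_T \cdot h_v = 1$. Then
$h_T = p_Tc_T + q_Th_v$ for some $q_T \in \ZZ$. For a white vertex the
$c_T$ sum to zero in homology, so \eqref{eq:charge} holds with
$k_v = \sum_{T \in \calT_v} q_T/p_T$.

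\subsection*{The core of a cover}

A connected finite cover $\tilde M$ of $M$, with the induced
orientation, is a graph manifold whose pieces are the components of the
preimages of the pieces of $M$. A piece $\tilde M_i$ over $M_v$ has a
\emph{fiber degree} $f_i$ and a \emph{base degree}
$d_i = \chi_i/\chi_v$. It covers $M_v$ with degree $d_if_i$.

\begin{lemma}\label{lem:cover}
Suppose $\tilde M \to M$ has degree $n$. Then $k_i = d_ik_v/f_i$ for each
piece $\tilde M_i$ over $M_v$. The partition of the pieces of $\tilde M$
by their images is balanced, with quotient $\frac1n W(M)$. In particular,
$\core W(\tilde M) = \frac1n \core W(M)$.
\end{lemma}

\begin{proof}
Orient $h_i$ so that it maps to $f_ih_v$. Suppose
$\tilde T \in \calT_i$ lies over $T \in \calT_v$ and put
$j = w(\tilde T)$. Then $h_{\tilde T}$ maps to $f_jh_T$. If $b$ is the
degree of the corresponding boundary circle of the base, then $\tilde T$
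covers $T$ with degree $bf_i$. Comparing intersection numbers gives
$bf_i\, p_{\tilde T} = f_if_j\,p_T$. The degrees $b$ of the tori in
$\calT_i$ over $T$ sum to $d_i$, and so
\begin{equation}\label{eq:cover}
  \sum_{\tilde T \in \calT_i \text{ over } T}
  \frac{f_{w(\tilde T)}}{p_{\tilde T}} = \frac{d_i}{p_T}.
\end{equation}
The vertices $i$ and $v$ have the same color. If they are white, we push
\eqref{eq:charge} forward to $M_v$ and use \eqref{eq:cover} to obtain
$k_if_i = d_ik_v$. If they are black, both sides are zero.

Set $\mu_i = d_if_i/n$. These numbers sum to $1$ over each $v$. We have
$\kappa_i\mu_i = d_i^2k_v/(n\chi_i^2) = \kappa_v/n$. Since
$d_j/\chi_j = 1/\chi_w$ for $j$ over $w$, equation \eqref{eq:cover} gives
\[
  \sum_{j \text{ over } w} a_{ij}\mu_j
  = \frac{1}{n\chi_i\chi_w} \sum_{T \in \calT_v,\ w(T) = w}
    \frac{d_i}{p_T}
  = \frac{a_{vw}}{n}.
\]
The last statement follows from Corollary~\ref{cor:core}.
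\end{proof}

\subsection*{Covers of the pieces}

We call $M$ \emph{coherent} if its fibers have been oriented so that
$h_T = h_{w(T)}$ for every glued torus $T$. A cover of a coherent
manifold is coherent for the lifted orientations. The next lemma is
standard; compare~\cite{KL,LW}.

\begin{lemma}\label{lem:reduce}
Every graph manifold has a finite cover that is coherent and in which
every base surface has positive genus.
\end{lemma}

\begin{proof}
Cap each boundary circle of $\Sigma_v$ by a disk with one cone point of
order $4$. The resulting orbifold is hyperbolic, so it is finitely
covered by a closed hyperbolic surface. This gives a cover of $\Sigma_v$
of positive genus that has degree $4$ on every boundary circle. Its
product with the $4$--fold cover of $S^1$ is a cover of $M_v$ in which
each torus over a boundary torus $T$ corresponds to the subgroup
$4H_1(T)$. Take enough copies of these covers that the total degree is
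the same over each piece. Glue them in pairs along their boundaries and
pass to a component.

Next, orient the fibers arbitrarily and write
$h_T = \varepsilon_T h_{w(T)}$. The tori $T$ and $\bar T$ are oppositely
oriented, so $\varepsilon_T = \varepsilon_{\bar T}$. These signs define a
double cover of the dual graph, in which $(v,s)$ is joined to
$(w(T),\varepsilon_Ts)$ for $s = \pm1$. In the corresponding cover of the
manifold, orient the fiber of $(v,s)$ by $sh_v$. Each component is then
coherent.
\end{proof}

We use the following description of the covers of a surface.

\begin{lemma}[{Neumann~\cite[Lemma~3.2]{Neumann01}}]\label{lem:neumann}
Suppose $\Sigma$ is a compact connected orientable surface of positive
genus, and that a partition of $d$ is assigned to each boundary circle.
There is a connected cover of degree $d$ whose boundary degrees are the
given partitions if and only if the total number of parts has the same
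parity as $d\chi(\Sigma)$.
\end{lemma}

\begin{lemma}\label{lem:piece}
Suppose $M$ is as in Lemma~\ref{lem:reduce}. Let $f_v$ be positive
integers and let $X$ and $B$ be positive even integers, with $B$ at least
the number of components of $\partial M$. Assume that for each $v$:
\begin{enumerate}
\item $d_v = X/\chi_v$ is an integer and $d_v \geq B$,
\item $n_T = d_v/(p_Tf_{w(T)})$ is an even integer for each
  $T \in \calT_v$, and
\item $d_vk_v/f_v$ is an integer.\label{enum:charge}
\end{enumerate}
Then $M_v$ has a connected cover with fiber degree $f_v$ and base degree
$d_v$ that has exactly $n_T$ tori over each $T \in \calT_v$, all
corresponding to the subgroup
$\la f_vh_v, f_{w(T)}h_{w(T)} \ra$ of $H_1(T)$. If $v$ is black, this
cover can be chosen to have exactly $B$ tori over $\partial M$.
\end{lemma}

\begin{proof}
To the circle $c_T$ assign the partition of $d_v$ into $n_T$ parts equal
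to $p_Tf_{w(T)}$. If $v$ is black, assign partitions with $B$ parts in
total to the remaining circles. The number of parts is even, as is
$d_v\chi(\Sigma_v) = -X$. So Lemma~\ref{lem:neumann} provides a cover
$\tilde\Sigma \to \Sigma_v$.

Define a homomorphism $H_1(\tilde\Sigma \times S^1) \to \ZZ/f_v\ZZ$ that
sends $h_v$ to $1$ and each boundary circle $\tilde c$ over $c_T$ to
$-f_{w(T)}q_T$. Such a homomorphism exists as long as the values on all
of the boundary circles of $\tilde\Sigma$ sum to zero. If $v$ is black,
we arrange this using a circle over $\partial M$. If $v$ is white, the
sum is
\[
  -\sum_{T \in \calT_v} n_Tf_{w(T)}q_T = -d_vk_v,
\]
which is zero modulo $f_v$ by \eqref{enum:charge}.

Take the cover corresponding to the kernel. As $h_v$ maps to a
generator, the fiber degree is $f_v$ and each boundary torus of
$\tilde\Sigma \times S^1$ has connected preimage. The kernel contains
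$f_vh_v$ and $\tilde c + f_{w(T)}q_Th_v = f_{w(T)}h_T$. These two classes
span a subgroup of index $f_v$ in $\la \tilde c, h_v \ra$, so they span
the subgroup corresponding to the torus above $\tilde c \times S^1$.
\end{proof}

The covers that we assemble from these pieces will be recognized by the
following special case of Waldhausen's classification~\cite{Waldhausen}.

\begin{lemma}\label{lem:unique}
Suppose $M$ and $N$ are coherent and $p_T = 1$ for all of their glued
tori. Suppose there is an isomorphism of their dual graphs that preserves
$\chi_v$, $k_v$ and the number of unglued boundary tori of each piece.
Then there is an orientation-preserving homeomorphism $M \to N$.
\end{lemma}

\begin{proof}
Corresponding base surfaces have the same genus. We may therefore
identify corresponding pieces, preserving the orientations of the bases
and fibers and matching the boundary tori as the isomorphism prescribes.
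The neighboring fibers are $h_T = c_T + q_Th_v$ in $M$ and
$h'_T = c_T + q'_Th_v$ in $N$.

If $v$ is white, then $\sum q_T = k_v = \sum q'_T$. If $v$ is black, then
$\Sigma_v$ has a boundary circle other than the $c_T$. In both cases
there is a map $g \colon \Sigma_v \to S^1$ with degree $q'_T - q_T$ on
each $c_T$. The homeomorphism $(x,\theta) \mapsto (x,\theta + g(x))$
fixes $h_v$ and takes $h_T$ to $h'_T$. By coherence, the two
homeomorphisms obtained on the two sides of a glued torus agree on the
basis $h_v, h_{w(T)}$ of its homology. Hence they are isotopic, and they
fit together after an adjustment in a collar.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmA}}

If $M$ and $N$ have a common oriented finite cover, then their cores are
proportional by Lemma~\ref{lem:cover}. The converse is the next
proposition.

\begin{proposition}\label{prop:common}
Suppose $\core W(M)$ and $\core W(N)$ are proportional. Then $M$ and $N$
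have finite covers that are homeomorphic, preserving orientation.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cover} we may assume that $M$ and $N$ are as in
Lemma~\ref{lem:reduce}. We use primed indices for $N$. Let
$C = \core W(M)$, with entries $a_{\alpha\beta}$ and $\kappa_\alpha$, and
identify $\core W(N)$ with $\lambda C$. The pieces of both manifolds are
now divided into classes indexed by the vertices of $C$, with weights
$\mu_v$ and $\mu_{v'}$. We say that $T \in \calT_v$ \emph{runs from
$\alpha$ to $\beta$} if $v \in \alpha$ and $w(T) \in \beta$, and
likewise in $N$. In this case $a_{\alpha\beta} > 0$.

\medskip\noindent{\it Step I\textup{:} Choosing the degrees.}
Fix a positive integer $F$ such that all of the numbers
\[
  f_v = \frac{F\chi_v}{\mu_v}, \qquad
  f_{v'} = \frac{\lambda F\chi_{v'}}{\mu_{v'}}
\]
are integers. Fix a positive even $B$ that is at least the number of
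boundary components of $M$ and of $N$. Let $X = tF$, where $t$ is chosen
below. Writing $w = w(T)$ and $w' = w(T')$, the numbers in
Lemma~\ref{lem:piece} become
\begin{equation}\label{eq:nT}
  n_T = \frac{t\mu_w}{\chi_v\chi_wp_T}, \qquad
  n_{T'} = \frac{t\mu_{w'}}{\lambda\chi_{v'}\chi_{w'}p_{T'}}.
\end{equation}
For $v$ and $v'$ in the class $\alpha$ we also have
\begin{equation}\label{eq:charges}
  \frac{d_vk_v}{f_v} = t\kappa_v\mu_v = t\kappa_\alpha
  = \frac{t\kappa_{v'}\mu_{v'}}{\lambda} = \frac{d_{v'}k_{v'}}{f_{v'}}.
\end{equation}
By \eqref{eq:nT} and Definition~\ref{def:balanced}, the sum of $n_T$ over
the tori in $\calT_v$ that run from $\alpha$ to $\beta$ is
$ta_{\alpha\beta}$. The same holds for $\calT_{v'}$. When $T$ and $T'$
both run from $\alpha$ to $\beta$, put
\[
  n_{T,T'} = \frac{n_Tn_{T'}}{ta_{\alpha\beta}},
\]
and put $n_{T,T'} = 0$ for all other pairs. Then for $v$ and $v'$ in the
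same class, and for $T \in \calT_v$ and $T' \in \calT_{v'}$,
\begin{equation}\label{eq:margins}
  \sum_{U' \in \calT_{v'}} n_{T,U'} = n_T, \qquad
  \sum_{U \in \calT_v} n_{U,T'} = n_{T'}.
\end{equation}
Each of $X$, $d_v$, $d_{v'}$, $t\kappa_\alpha$ and $n_{T,T'}$ is a fixed
rational multiple of $t$. Choose $t$ so that all of them are even
integers and $d_v, d_{v'} \geq B$. Lemma~\ref{lem:piece} now applies to
both $M$ and $N$.

\medskip\noindent{\it Step II\textup{:} Building the dual graph.}
Choose a positive integer $R$ such that all $R\mu_v\mu_{v'}$ are
integers. For each pair $v,v'$ in the same class, take $R\mu_v\mu_{v'}$
vertices of type $(v,v')$. Give each of them $n_{T,T'}$ half-edges of
type $(T,T')$, for all $T \in \calT_v$ and $T' \in \calT_{v'}$. When $T$
and $T'$ run from $\alpha$ to $\beta$, the total number of half-edges of
type $(T,T')$ is
\[
  \frac{R\,(\mu_vn_T)(\mu_{v'}n_{T'})}{ta_{\alpha\beta}}.
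\]
By \eqref{eq:nT} and the symmetry of $(a_{\alpha\beta})$, this is also
the number of half-edges of the distinct type $(\bar T,\bar T')$. Join
the half-edges of these two types in pairs, and let $\calG$ be a
component of the resulting graph.

\medskip\noindent{\it Step III\textup{:} Assembling the covers.}
At each vertex of $\calG$ of type $(v,v')$, place the cover of $M_v$ from
Lemma~\ref{lem:piece}. By \eqref{eq:margins}, its tori over $T$ can be
matched with the half-edges at this vertex whose type has first entry
$T$. The two tori assigned to an edge of $\calG$ cover the same torus of
$M$, and both correspond to the subgroup $\la f_vh_v, f_wh_w \ra$. Gluing
them by an isomorphism of covers, we obtain a finite cover
$\tilde M \to M$ with dual graph $\calG$. In the same way we obtain a
finite cover $\tilde N \to N$ with dual graph $\calG$.

Both covers are coherent. The homology of each glued torus is spanned by
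the two fibers, so all intersection numbers are $1$. Every base surface
has Euler characteristic $-X$, and every black piece has $B$ unglued
tori. By Lemma~\ref{lem:cover} and \eqref{eq:charges}, a vertex whose
type lies in the class $\alpha$ has charge $t\kappa_\alpha$ in both
covers. Lemma~\ref{lem:unique} completes the proof.
\end{proof}

\begin{example}\label{ex:two}
Suppose $M$ is closed and has two pieces, neither of which is glued to
itself. The partition with one class is balanced exactly when
$\kappa_1 = \kappa_2$, and the quotient then has entries $a_{12}/2$ and
$\kappa_1/2$. So among such manifolds, the unordered pair
$\{\kappa_1/a_{12},\, \kappa_2/a_{12}\}$ is a complete invariant of
oriented commensurability. Compare~\cite{Neumann97}.
\end{example}

\section{Graph manifold groups and RAAGs}\label{sec:groups}

We next consider abstract isomorphisms. If the manifolds have boundary,
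these need not respect the peripheral structure and need not be induced
by homeomorphisms. We show that they nevertheless preserve the weighted
graph, apart from certain signs, and deduce Theorems~\ref{thmB}
and~\ref{thmC}.

\subsection*{Commuting elements}

The group $G = \pi_1(M)$ acts without inversions on the Bass--Serre tree
$\mathbb{T}_M$ of the decomposition into pieces; see~\cite{Serre}. The
stabilizer $G_x$ of a vertex is the product of a non-abelian free group
with its center $Z_x \cong \ZZ$, which is generated by the fiber. The
stabilizer of an edge $[x,y]$ is $\ZZ^2$. It contains $Z_x \times Z_y$ as
a subgroup of index $p_T$, where $T$ is the corresponding torus.

Distinct boundary subgroups of a hyperbolic surface group, including
distinct conjugates, intersect trivially. Hence the stabilizers of two
distinct edges at $x$ intersect in $Z_x$. It follows that a path with
three edges has trivial pointwise stabilizer, and that the fixed set of
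$Z_x$ is the ball of radius one about $x$.

The conclusion of the next proposition is familiar from JSJ theory. The
proof is Clay's argument from~\cite[Section~3]{Clay}, which rests on an
observation of Culler and Vogtmann~\cite{CV}: an element preserves the
axis, or the fixed set, of every element that it commutes with.

\begin{proposition}\label{prop:tree}
Suppose $\varphi \colon \pi_1(M) \to \pi_1(N)$ is an isomorphism. Then
there is a $\varphi$--equivariant isomorphism
$\mathbb{T}_M \to \mathbb{T}_N$.
\end{proposition}

\begin{proof}
Let $\pi_1(M)$ act on $\mathbb{T}_N$ through $\varphi$, and let $z$
generate $Z_x$. Suppose $z$ is hyperbolic. Then $G_x$ acts on the axis of
$z$ by translations, and so the commutator subgroup of $G_x$ fixes an
edge. This is impossible, since that subgroup is free and non-abelian.
Thus $z$ is elliptic. Its fixed set is $G_x$--invariant and has diameter
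at most two. Therefore $G_x$ fixes a vertex $x'$, which is unique because
$G_x$ is non-abelian.

Applying the same reasoning to $\varphi^{-1}$, we see that
$x \mapsto x'$ is an equivariant bijection on vertices. In particular
$\varphi$ matches the vertex stabilizers and their centers. Adjacent
vertices have commuting centers. Conversely, if $Z_y$ commutes with
$Z_x$, then $Z_y$ preserves the ball of radius one about $x$ and so fixes
$x$. Hence $y$ is equal or adjacent to $x$. This shows that the bijection
preserves adjacency.
\end{proof}

A \emph{white component} of $W(M)$ is a component of the subgraph of the
dual graph spanned by the white vertices.

\begin{corollary}\label{cor:flip}
Suppose $\pi_1(M) \cong \pi_1(N)$. Then, up to isomorphism, $W(N)$ is
obtained from $W(M)$ by negating $\kappa$ on some of the white
components.
\end{corollary}

\begin{proof}
Proposition~\ref{prop:tree} identifies the dual graphs. The
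identification preserves $\chi_v$, which is one less than the rank of
$G_x/Z_x$, and it preserves the indices $p_T$. Thus it preserves the
matrix $a$. The induced map $H_1(M_v;\QQ) \to H_1(N_{v'};\QQ)$ sends
$h_v$ to $\sigma h_{v'}$ and $h_T$ to $\tau_Th_{T'}$, for some signs
$\sigma$ and $\tau_T$.

The only relation among the boundary circles of $\Sigma_v$ is that their
sum vanishes. So the classes $h_v$ and $h_T$, for $T \in \calT_v$, are
independent if $v$ is black. If $v$ is white, then \eqref{eq:charge} is
the only relation among them, up to scale. Hence colors are preserved.
Moreover, for a white vertex the signs $\tau_T$ have a common value
$\tau$, and $k_{v'} = \sigma\tau k_v$. The sign $\sigma\tau$ records
whether $H_1(T) \to H_1(T')$ preserves orientation, for any
$T \in \calT_v$. It is therefore the same at adjacent white vertices.
\end{proof}

\subsection*{Doubling}

The following construction removes the ambiguity in the signs.

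\begin{definition}\label{def:double}
Suppose $W$ has black and white vertices only, with $\kappa = 0$ on the
black ones. The \emph{double} $DW$ has one copy of each black vertex and
two copies $(v,+)$ and $(v,-)$ of each white vertex. The entry of $DW$
between copies of $v$ and $w$ is $a_{vw}/2$ if at least one of them is
black. Between $(v,s)$ and $(w,s')$ it is $a_{vw}$ if $s = s'$ and zero
otherwise. We set $\kappa_{(v,\pm)} = \pm\kappa_v$ and keep $\kappa = 0$
on the black vertices.
\end{definition}

Negating $\kappa$ on a white component does not change $DW$ up to
isomorphism, as we can exchange the two copies of that component. Also, a
balanced partition $\calP$ of $W$ gives a balanced partition of $DW$, by
taking two copies of each white class and keeping the weights. The
quotient is $D(W/\calP)$. By Lemma~\ref{lem:cover} and
Corollary~\ref{cor:core}, for a cover $\tilde M \to M$ of degree $n$ we
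obtain
\begin{equation}\label{eq:double}
  \core DW(\tilde M) = \tfrac1n \core DW(M).
\end{equation}

\begin{lemma}\label{lem:hat}
Suppose $M$ has non-empty boundary. Then there is a graph manifold
$\hat M$ such that $\pi_1(\hat M)$ is commensurable with $\pi_1(M)$ and
$\core W(\hat M)$ is proportional to $\core DW(M)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:reduce} and \eqref{eq:double}, we may assume that all
base surfaces have positive genus. In each black piece choose a torus
that is the product of $S^1$ with a non-separating curve. Let $M_2$ be
the double cover of $M$ dual to the union of these tori. Each black
piece has connected preimage, with base degree two. The union of the
white pieces lifts to two disjoint sheets, which we label $+$ and $-$.
Every glued torus has two lifts. Thus $W(M_2)$ agrees with $DW(M)$,
except that $\kappa$ has not been negated on the $-$ sheet.

Consider each torus $T$ along which a black piece $M_v$ of $M_2$ is glued
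to the $-$ sheet. Modify the gluing by the reflection of $T$ that fixes
$h_v$ and reverses $c_T$. Reverse the orientation of the $-$ sheet. The
result is an oriented graph manifold $\hat M$ with $W(\hat M) = DW(M)$.

Since $v$ is black, the circles $c_T$ with $T \in \calT_v$ represent part
of a free basis of $\pi_1(\Sigma_v)$. Inverting some of these basis
elements defines an automorphism of $\pi_1(M_v)$ that induces the chosen
reflections and is the identity on the other glued tori. Hence the
graphs of groups of $\hat M$ and $M_2$ are isomorphic, and
$\pi_1(\hat M) \cong \pi_1(M_2)$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmB}}

Suppose finite covers $\tilde M$ and $\tilde N$ have isomorphic
fundamental groups. By Corollary~\ref{cor:flip}, both are closed or both
have boundary. In the closed case there is a single white component, so
$W(\tilde M)$ is isomorphic to $W(\tilde N)$ or $W(-\tilde N)$, and we
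apply Lemma~\ref{lem:cover}. In the other case $DW(\tilde M)$ is
isomorphic to $DW(\tilde N)$, and we apply \eqref{eq:double}.

For the converse, apply Theorem~\ref{thmA} to $M$ and $\pm N$ in the
closed case. In the other case, apply it to the manifolds $\hat M$ and
$\hat N$ of Lemma~\ref{lem:hat}. \qed

\subsection*{Proof of Theorem~\ref{thmC}}

We recall the graph manifold with fundamental group
$A(\Gamma)$~\cite{Droms,BN}. For each vertex $v$ of valence at least two,
let $\Sigma_v$ be a planar surface with $\val v + 1$ boundary circles.
All but one of these circles form a free basis of $\pi_1(\Sigma_v)$,
which we identify with the set of neighbors of $v$. We identify the fiber
with $v$. When two such vertices $v$ and $w$ are adjacent, glue the
boundary tori of $M_v$ and $M_w$ that carry $\la v,w \ra$, using the
identity of this group. As $\Gamma$ is a tree, the resulting manifold $M$
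is orientable and $\pi_1(M) \cong A(\Gamma)$.

Every piece is black, $\chi_v = \val v - 1$, and every $p_T$ is $1$. So
$W(M) = W(\Gamma)$ and $DW(M) = \frac12 W(\Gamma)$. Now apply
Theorem~\ref{thmB}. \qed

\begin{example}\label{ex:three}
The path with three edges has a core with one vertex. Hence $A(\Gamma)$
is commensurable with the RAAG on this path if and only if the partition
of $W(\Gamma)$ with one class is balanced. Equivalently, there are
positive numbers $x_w$, indexed by the vertices of valence at least two,
such that at each of these vertices $v$ the sum of the neighboring $x_w$
is $\val v - 1$.
\end{example}

\begin{example}\label{ex:paths}
Let $\Gamma$ be the path with $4k+2$ edges, where $k \geq 1$. Then
$W(\Gamma)$ is a path $v_1,\ldots,v_{4k+1}$ with all non-zero entries
equal to $1$. Divide it into three classes, according to whether the
index is $1$ modulo $4$, is $3$ modulo $4$, or is even. Use uniform
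weights on the first two classes. Give $v_{4j}$ the weight $j/(k^2+k)$
and $v_{4j+2}$ the weight $(k-j)/(k^2+k)$. This partition is balanced,
and the quotient is a path with entries $1/(k+1)$ and $1/k$.

The quotient is $W(\Gamma')$, where $\Gamma'$ is the tree of diameter
four whose center has two neighbors, carrying $k+1$ and $k$ leaves. We
recover the commensurability of $A(\Gamma)$ and $A(\Gamma')$ found
in~\cite{CKZ2}.
\end{example}

\section{Surface amalgams}\label{sec:amalgams}

A \emph{surface amalgam} is a connected complex $Y$ made from finitely
many circles and finitely many compact connected orientable surfaces with
non-empty boundary and negative Euler characteristic. Each boundary
component is attached to one of the circles by a homeomorphism, and each
circle receives at least three of them. Connected finite covers of
surface amalgams are surface amalgams. Lafont proved that two surface
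amalgams with isomorphic fundamental groups are
homeomorphic~\cite{Lafont}. So the question is again when there is a
common finite cover.

The weighted graph $W(Y)$ has a vertex for each surface $S$ and each
circle $c$. The surfaces all have one color, and each circle is colored
by the number of boundary components attached to it. Let
$\chi_S = -\chi(S)$ and let $m_{Sc}$ be the number of boundary components
of $S$ attached to $c$. We set
\[
  a_{Sc} = a_{cS} = \frac{m_{Sc}}{\chi_S}, \qquad
  \kappa_S = \frac{1}{\chi_S},
\]
and all other entries are zero.

\subsection*{Proof of Theorem~\ref{thmD}}

Let $\tilde Y \to Y$ be a cover of degree $n$. Give each surface and each
circle of $\tilde Y$ the weight $d/n$, where $d$ is the degree with which
it covers its image. Suppose $\tilde S$ covers $S$ with degree
$d = \chi_{\tilde S}/\chi_S$. The degrees of the circles over $c$,
counted once for each boundary component of $\tilde S$ attached to them,
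sum to $d\,m_{Sc}$. Also, each circle over $c$ receives exactly $m_{Sc}$
boundary components of surfaces over $S$. These facts say that the
partition by images is balanced, with quotient $\frac1n W(Y)$. By
Lafont's theorem and Corollary~\ref{cor:core}, commensurable groups have
proportional cores.

For the converse, suppose $\core W(Y) = C$ and $\core W(Y') = \lambda C$,
with weights $\mu$. The covers in the proof of Lemma~\ref{lem:reduce},
together with the $4$--fold covers of the circles, allow us to assume
that all surfaces have positive genus. After passing to a double cover of
the dual graph if necessary, we can also orient the surfaces and circles
so that all attaching maps preserve orientation. An amalgam with this
property is determined up to homeomorphism by its dual graph and the
numbers $\chi_S$.

Let $\alpha$ be a class of circles and $\beta$ a class of surfaces. For
$c \in \alpha$ we have
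$a_{\alpha\beta} = \kappa_\beta \sum_{S \in \beta} m_{Sc}$. So every
circle in $\alpha$ receives $m_{\alpha\beta} = a_{\alpha\beta}/\kappa_\beta$
boundary components from the surfaces in $\beta$. This ratio is unchanged
by scaling, so it is the same for $Y$ and $Y'$.

Choose $F$ so that $f_c = F/\mu_c$ and $f_{c'} = \lambda F/\mu_{c'}$ are
positive integers, and let $X = tF$. For boundary components $e$ of $S$
and $e'$ of $S'$, attached to $c$ and $c'$, put
\[
  n_e = \frac{X}{\chi_Sf_c} = \frac{t\mu_c}{\chi_S}, \qquad
  n_{e'} = \frac{X}{\chi_{S'}f_{c'}} = \frac{t\mu_{c'}}{\lambda\chi_{S'}}.
\]
For a fixed $S \in \beta$, the $n_e$ with $c \in \alpha$ sum to
$ta_{\alpha\beta}$, and likewise in $Y'$. When $S,S' \in \beta$ and
$c,c' \in \alpha$, put $n_{e,e'} = n_en_{e'}/(ta_{\alpha\beta})$. For
fixed $S$ and $S'$, these numbers sum to $n_e$ over $e'$ and to $n_{e'}$
over $e$. Choose $t$ so that $X$ and all $n_{e,e'}$ are even integers.
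By Lemma~\ref{lem:neumann}, $S$ has a connected cover of degree
$X/\chi_S$ with $n_e$ boundary components of degree $f_c$ over each $e$.
The same holds for $S'$.

Now let $R$ be a sufficiently divisible positive integer. For
$S,S' \in \beta$, take $R\mu_S\mu_{S'}/\kappa_\beta$ vertices of type
$(S,S')$, each with $n_{e,e'}$ half-edges of type $(e,e')$. Since
$\mu_S/\chi_S = \kappa_\beta$ and
$\mu_{S'}/\chi_{S'} = \lambda\kappa_\beta$, the total number of these
half-edges of type $(e,e')$ is
\begin{equation}\label{eq:amalgam}
  Rt\,\mu_c\mu_{c'}/m_{\alpha\beta}.
\end{equation}
For $c,c' \in \alpha$, take $Rt\mu_c\mu_{c'}$ vertices of type $(c,c')$.
Divide them equally among the bijections $\theta$ from the boundary
components attached to $c$ to those attached to $c'$ that preserve the
class of the surface. A vertex assigned to $\theta$ has one half-edge of
type $(e,\theta(e))$ for each $e$ attached to $c$. A proportion
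$1/m_{\alpha\beta}$ of the bijections send $e$ to $e'$, so the number of
these half-edges of type $(e,e')$ is also \eqref{eq:amalgam}.

Join the half-edges at surface vertices to half-edges of the same type at
circle vertices, and take a component. Placing the chosen cover of $S$ at
each vertex of type $(S,S')$, and the $f_c$--fold cover of $c$ at each
vertex of type $(c,c')$, gives a finite cover of $Y$. Using the second
entries instead gives a finite cover of $Y'$. The two covers have the
same dual graph, their attaching maps preserve orientation, and all of
their surfaces have Euler characteristic $-X$. Hence they are
homeomorphic. \qed

\end{document}
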